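\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}

\title[Asymmetric exclusion with shocks]{Asymmetric exclusion with shocks:\\
an algebraic rate in the hydrodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

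\begin{document}

\begin{abstract}
  The density of the asymmetric simple exclusion process on a torus
  with $N^d$ sites converges, in the Euler scaling, to the entropy
  solution of $\pt u+\Div(m\,u(1-u))=0$. We prove that for $d\ge2$
  and an initial profile of bounded variation, the error is at most
  $CN^{-1/4}(\log N)^{7/4}$ on every bounded time interval, regardless
  of shocks. The bound holds for the mean Hamming distance to a local
  equilibrium, and therefore for all local observables. The proof is a
  doubling of variables in which the dissipation is used to control a
  product term. An example shows that no exponent larger than $1/2$ is
  possible.
\end{abstract}

\maketitle

\section{Introduction}

Consider particles on the discrete torus $\T_N^d=(\Z/N\Z)^d$, $d\ge2$,
that evolve according to the generator
\begin{equation}\label{eq:generator}
  \mathcal L_N\phi(\eta)=N\sum_{x,z}p(z)\,\eta(x)\big(1-\eta(x+z)\big)
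  \big(\phi(\eta^{x,x+z})-\phi(\eta)\big).
\end{equation}
Here $\eta(x)\in\{0,1\}$ is the number of particles at $x$, the jump
rates $p$ have finite range, and $\eta^{x,y}$ is $\eta$ with the values
at $x$ and $y$ interchanged. This is the asymmetric simple exclusion
process in the Euler scaling. By a theorem of Rezakhanlou \cite{Rez},
its density converges as $N\to\infty$ to the entropy solution of
\begin{equation*}
  \pt u+\Div\big(m\,u(1-u)\big)=0,\quad u|_{t=0}=u_0,
  \qquad m=\sum_z z\,p(z).
\end{equation*}

That theorem is proved by compactness and gives no rate. The
quantitative methods known to us require either a smooth solution or a
single space dimension. The purpose of this paper is to obtain an
algebraic rate in several dimensions that remains valid after shocks
have formed. Let $u^N(t,x)$ be the mean of $u(t)$ over the cell that
corresponds to the site $x$. The main result is Theorem~\ref{thm:main}:

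\textit{Let $u_0$ have bounded variation, and let $\eta_0$ have the
  product law with means $u^N(0,x)$. Then $\eta$ can be coupled with
  stationary exclusion processes $\xi^\kappa$ of density
  $\kappa\in[0,1]$ in such a way that
  \begin{equation*}
    \frac1{N^d}\sum_x\E\abs{\eta_t(x)-\xi_t^{u^N(t,x)}(x)}
    \le CN^{-1/4}(\log N)^{7/4},\qquad 0\le t\le T.
  \end{equation*}
  In particular, $N^{-d}\sum_x|\E\eta_t(x)-u^N(t,x)|$ obeys the same
  bound.}

The strategy resembles that of the stability proof for degenerate diffusion by
Coclite, Holden, and Risebro \cite{CHR}, which builds on Carrillo
\cite{Car}. There one doubles the variables following Kru\v zkov
\cite{Kru}, spends the dissipation on the product term that couples the
two solutions, and removes the small parameters together rather than
one at a time. In our case one of the two solutions is the particle
system. A site where $\eta$ exceeds the comparison process $\xi$, or
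falls short of it, is a positive or negative \emph{discrepancy}. The
dissipation is the rate at which opposite discrepancies annihilate, and
the product term is the product of their local densities $a$ and $b$.

The doubling is carried out in Section~\ref{sec:doubling}. The
microscopic entropy $a+b$ is not a convex function of the level
$\kappa$. We split it into a Kru\v zkov entropy and a nonnegative
remainder, and treat the remainder with Ole\u\i nik's one-sided bound
\cite{Ole}. The microscopic and macroscopic entropy fluxes then agree
up to $ab$ and the square of an equilibrium fluctuation, see
\eqref{eq:algebra}.

It remains to bound $ab$. The dissipation only sees discrepancies that
are within jumping distance, whereas $a$ and $b$ are averages over a
distance $N^{1/4}$. The usual argument, due to Liggett \cite{Lig},
forces two discrepancies to meet, and it loses a constant factor for
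every step they must take. We argue differently. The maximum and the
minimum of $\eta$ and $\xi$ are themselves exclusion processes, apart
from rare defects, and each defect changes the entropy by no more than
about $\log N$. Hence the entropy production method applies to all four
processes, and a quadratic identity between them gives
Theorem~\ref{thm:order}:

\textit{The mean of $ab$ over space, time, and the randomness is at
  most $CN^{-1/2}(\log N)^{3/2}$.}

There is a large literature on hydrodynamic limits, for which we refer
to \cite{KL}. In one dimension the Euler limit goes back to Rost
\cite{Ros} and Andjel and Vares \cite{AV}. Variational formulas
\cite{Sep} and exact solutions \cite{Joh} give much finer information
there, but they rely on a height function. The closest earlier results
in several dimensions are those of Rezakhanlou \cite{Rez}, from whom we
take the microscopic entropy inequality \eqref{eq:micro}, and Landim
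\cite{Lan}. Both are qualitative. Yau's relative entropy method
\cite{Yau}, and the first-order correction of Landim, Olla, and Yau
\cite{LOY}, need a smooth solution. Rates in the diffusive scaling are
found in \cite{GOVW,JM,MM}, among others; the approach of Menegaki and
Mouhot \cite{MM} is also based on an $L^1$ coupling. The use of entropy
production is due to Guo, Papanicolaou, and Varadhan \cite{GPV}. Our
Lemma~\ref{lm:static} is a version of the second-order
Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{GJ}, and its
proof uses an integration by parts as in \cite{JM}. Doubling of
variables was first used for error estimates by Kuznetsov \cite{Kuz}.
The exponent $1/4$ arises in the same way as in \cite{CCL}, from an
$L^2$-type bound that replaces a missing bound on the total variation.

In Section~\ref{sec:local} we deduce rates for local equilibrium, block
averages, and the empirical measure. We also give an example in which
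the error is at least of order $N^{-1/2}$. Thus the best exponent lies
in $[1/4,1/2]$; we do not determine it.

That example, with a drift along one axis and symmetric jumps across
it, is a simple microscopic model of traffic on many lanes. Shocks are
the typical behaviour of such models, and an error estimate is of
little use for them unless it survives shock formation.

\section{Doubling of variables and the rate of convergence}
\label{sec:doubling}

We compare the process $\eta_t$ generated by \eqref{eq:generator} with
the solution of
\begin{equation}\label{eq:cl}
  \begin{cases}
    \pt u+\Div\big(m\,u(1-u)\big)=0,& (t,y)\in(0,\infty)\times\T^d,\\
    u(0,y)=u_0(y),& y\in\T^d=\R^d/\Z^d.
  \end{cases}
\end{equation}
With $Q=[0,1/N)^d$ we write $u^N(t,x)=N^d\int_Q u(t,x/N+y)\,dy$. Our
hypotheses are:
\begin{enumerate}
\renewcommand{\theenumi}{\textup{(H.\arabic{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
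\item\label{ass:p} $d\ge2$, and $p\colon\Z^d\to[0,\infty)$ has a finite
  support that generates the group $\Z^d$, with $p(0)=0$;
\item\label{ass:u} $u_0\in BV(\T^d)$ and $0\le u_0\le1$;
\item\label{ass:eta} the variables $\eta_0(x)$ are independent, with
  means $u^N(0,x)$.
\end{enumerate}
Throughout, $T\ge1$ is fixed and $N$ is large. All constants depend
only on $d$, $p$, $T$, and $\abs{u_0}_{BV}$. For a function $\phi$ on
$\T_N^d$, random or not, set
\begin{equation*}
  \av{\phi}=\frac1{N^d}\sum_x\E\phi(x),\qquad
  \tau_y\phi(x)=\phi(x+y),\qquad \nabla_i\phi=\tau_{e_i}\phi-\phi.
\end{equation*}

\begin{definition}
  A function $u\in C([0,\infty);L^1(\T^d))$ with values in $[0,1]$ and
  $u(0)=u_0$ is an entropy solution of \eqref{eq:cl} if
  \begin{equation}\label{eq:kruzkov}
    \pt\abs{u-\kappa}+\Div\big(m\abs{u-\kappa}(1-u-\kappa)\big)\le0
  \end{equation}
  in the sense of distributions for every $\kappa\in[0,1]$.
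\end{definition}

By \cite{Kru} there is exactly one entropy solution, it is the limit of
the viscous approximations, and it satisfies
\begin{equation}\label{eq:BV}
  \norm{u(t,\cdot+y)-u(s,\cdot)}_{L^1(\T^d)}\le C(\abs y+\abs{t-s}).
\end{equation}
We need a substitute for \eqref{eq:kruzkov} for entropies that are not
convex.

\begin{lemma}\label{lm:oleinik}
  If $\beta\colon[0,1]\to[0,\infty)$ is continuous, then in the sense
  of distributions
  \begin{equation*}
    \pt\beta(u)+\Div\big(m(1-2u)\beta(u)\big)\le\frac{\beta(u)}t.
  \end{equation*}
\end{lemma}

\begin{proof}
  Put $c(u)=m(1-2u)$. For a smooth solution with viscosity $\mu$, the
  function $v=\Div c(u)$ satisfies
  $\pt v+c(u)\cdot\nabla v+v^2=\mu\Delta v$. Hence $v\le1/t$ by the
  maximum principle, and in the limit $\Div c(u)\le1/t$.

  By uniform approximation we may assume $\beta\in C^1$. By
  \eqref{eq:BV}, $u$ has locally bounded variation in $(t,y)$, so the
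  chain rule \cite[Theorem 3.96]{AFP} applies. Off the jump set the
  equation says that the measure $\pt u+c(\tilde u)\cdot\nabla u$
  vanishes, $\tilde u$ being the approximate limit of $u$. On the jump
  set, with normal $(n_t,n_y)$, it says that $n_t+\{c\}\cdot n_y=0$.
  Here $\{\cdot\}$ is the mean of the two traces, and we write
  $[\cdot]$ for their difference. Since
  $[c\beta]=\{c\}[\beta]+\{\beta\}[c]$, we obtain
  \begin{equation*}
    \pt\beta(u)+\Div\big(c(u)\beta(u)\big)=\beta^*\Div c(u),
  \end{equation*}
  where $\beta^*=\beta(\tilde u)$ off the jump set and
  $\beta^*=\{\beta\}$ on it. As $\beta^*\ge0$ everywhere and
  $\beta^*=\beta(u)$ almost everywhere, the claim follows.
\end{proof}

All processes are constructed from the same clocks. To each pair
$(x,z)$ attach an independent Poisson clock of rate $Np(z)$. When it
rings, a configuration $\zeta$ is replaced by $M_{x,z}\zeta$, which has
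the smaller of $\zeta(x)$, $\zeta(x+z)$ at $x$ and the larger at $x+z$.
In other words,
\begin{equation*}
  M_{x,z}\zeta=\zeta+j_z\zeta(x)\,(\one_{x+z}-\one_x),\qquad
  j_z\zeta(x)=\zeta(x)\big(1-\zeta(x+z)\big).
\end{equation*}

\begin{definition}\label{def:coupling}
  Let the labels $\theta_0(x)$ be uniform on $[0,1]$, independent of
  each other and of the clocks. When the clock $(x,z)$ rings, the
  smaller of the labels at $x$ and $x+z$ is put at $x+z$ and the larger
  at $x$. We set $\xi_t^\kappa(x)=\one\{\theta_t(x)<\kappa\}$, and we
  let $\eta_t$ evolve by the maps $M_{x,z}$ from
  $\eta_0(x)=\one\{\theta_0(x)<u^N(0,x)\}$.
\end{definition}

Each $\xi^\kappa$ evolves by the maps $M_{x,z}$ as well. The Bernoulli
product measure $\nu_\kappa$ is invariant for \eqref{eq:generator}, see
\cite[Chapter 2]{KL}. So $\xi_t^\kappa$ has law $\nu_\kappa$ for all
$t$, each $\theta_t(x)$ is uniform, and
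\begin{equation}\label{eq:levels}
  \E\big|\xi_t^\kappa(x)-\xi_t^{\kappa'}(x)\big|=\abs{\kappa-\kappa'}.
\end{equation}
For two configurations $\eta$ and $\xi$ define
\begin{equation*}
  D^\pm=(\eta-\xi)^\pm,\quad
  A_z=D^+\tau_zD^-+D^-\tau_zD^+,\quad
  J_z[\xi]=j_z(\eta\vee\xi)-j_z(\eta\wedge\xi).
\end{equation*}
With $M=M_{x,z}$ we then have
\begin{equation}\label{eq:lattice}
  \begin{aligned}
    M\eta\vee M\xi&=M(\eta\vee\xi)-A_z(x)\one_x,\\
    M\eta\wedge M\xi&=M(\eta\wedge\xi)+A_z(x)\one_{x+z}.
  \end{aligned}
\end{equation}
Indeed, if $A_z(x)=0$, then $\eta$ and $\xi$ are ordered on
$\{x,x+z\}$, and $M$ preserves order. If $A_z(x)=1$, then both $M\eta$
and $M\xi$ equal $(0,1)$ on these two sites.

The two small parameters are fixed once and for all:
\begin{equation*}
  \sigma=N^{1/2},\qquad \eps=N^{-1/4}(\log N)^{3/4}.
\end{equation*}
Let $q_s$ be the kernel of $e^{s\Delta}$ on $\T_N^d$, where
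$\Delta=\sum_i(\tau_{e_i}+\tau_{-e_i}-2)$. Local averages are denoted
by $\bar\zeta=q_\sigma*\zeta$. As $d\ge2$, we have for $0\le s\le N^2$
\begin{equation}\label{eq:heat}
  q_s(0)\le\frac C{1+s},\qquad \sum_yq_s(y)\abs y\le C\sqrt s.
\end{equation}
Finally, let $t_j=j/N$. For $w\in\R^d$ with $\abs w\le\eps$, and for
$t_j\le t<t_{j+1}$, put
\begin{equation}\label{eq:xiw}
  k^w(t,x)=N^d\int_Qu\Big(t_j,\frac xN+w+y\Big)dy,\qquad
  \xi_t^{[w]}(x)=\one\{\theta_t(x)<k^w(t,x)\}.
\end{equation}
By \eqref{eq:BV}, the function $k=k^w$ satisfies
\begin{equation}\label{eq:k}
  \av{\abs{\tau_yk-k}}\le\frac{C\abs y}N,\quad
  \av{\abs{k(t_{j+1})-k(t_j)}}\le\frac CN,\quad
  \av{|k(t)-u^N(t)|}\le C\eps.
\end{equation}

\begin{theorem}[{\bf Rate of convergence}]\label{thm:main}
  Suppose that \ref{ass:p}, \ref{ass:u}, and \ref{ass:eta} hold, and
  let $u$ be the entropy solution of \eqref{eq:cl}. In the coupling of
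  Definition~\ref{def:coupling},
  \begin{equation}\label{eq:main}
    \sup_{0\le t\le T}\frac1{N^d}\sum_x
    \E\abs{\eta_t(x)-\xi_t^{u^N(t,x)}(x)}
    \le CN^{-1/4}(\log N)^{7/4}.
  \end{equation}
\end{theorem}

\begin{proof}
  We use the three estimates of Theorem~\ref{thm:order}, whose proof
  does not depend on the present one.

  Let $\gamma=q_{2\sigma}(0)^{1/2}\le CN^{-1/4}$. For $\kappa\in[0,1]$
  define
  \begin{align*}
    \alpha_s(x,\kappa)&=\E\,\overline{\abs{\eta_s-\xi_s^\kappa}}(x),\\
    \cJ_{z,s}(x,\kappa)&=\E\,\overline{J_z[\xi_s^\kappa]}(x),\\
    \beta_s(x,\kappa)&=\alpha_s(x,\kappa)
      -\E\abs{\bar\eta_s(x)-\kappa}+\gamma,\\
    \Psi_s(x,\kappa)&=(1-2\kappa)\alpha_s(x,\kappa)
      -\E\big[\abs{\bar\eta_s(x)-\kappa}(\bar\eta_s(x)-\kappa)\big].
  \end{align*}
  By \eqref{eq:levels} these functions are Lipschitz continuous in
  $\kappa$, with a constant independent of $s$, $x$, and $N$. For fixed
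  $N$ they are continuous in $s$, uniformly in $\kappa$. Since
  $\xi_s^\kappa$ has law $\nu_\kappa$,
  \begin{equation}\label{eq:variance}
    \E\big(\overline{\xi_s^\kappa}(x)-\kappa\big)^2
    =\kappa(1-\kappa)\,q_{2\sigma}(0)\le\gamma^2.
  \end{equation}
  Together with
  $\overline{\abs{\eta-\xi^\kappa}}\ge|\bar\eta-\overline{\xi^\kappa}|$
  this shows that $\beta_s\ge0$.

  We have two entropy inequalities. The first is for the particles.
  Because $\abs{\eta-\xi}=\eta\vee\xi-\eta\wedge\xi$, it follows from
  \eqref{eq:lattice} that
  \begin{equation}\label{eq:micro}
    \partial_s\alpha_s(x,\kappa)\le
    N\sum_zp(z)\big(\cJ_{z,s}(x-z,\kappa)-\cJ_{z,s}(x,\kappa)\big).
  \end{equation}
  The second is for $u=u(t,y)$, with $s$ and $x$ held fixed. Apply
  \eqref{eq:kruzkov} with the constant $\bar\eta_s(x)$, take the
  expectation, and add Lemma~\ref{lm:oleinik} for $\beta_s(x,\cdot)$.
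  Since
  \begin{equation*}
    \Psi_s(x,\kappa)=
    \E\big[\abs{\bar\eta_s(x)-\kappa}(1-\bar\eta_s(x)-\kappa)\big]
    +(1-2\kappa)\big(\beta_s(x,\kappa)-\gamma\big),
  \end{equation*}
  the result is
  \begin{equation}\label{eq:macro}
    \pt\alpha_s(x,u)+\Div_y\big(m\Psi_s(x,u)\big)
    \le\frac{\beta_s(x,u)}t+2\gamma\,m\cdot\nabla_yu.
  \end{equation}

  Now we double the variables. Let $\rho\ge0$ be a standard mollifier
  supported in $\abs w\le\eps$. Then, for $n=0,1,2$,
  \begin{equation}\label{eq:rho}
    \norm{\nabla^n\rho}_{L^1}
    +\sup_y\frac1{N^d}\sum_x\abs{\nabla^n\rho(y-x/N)}\le C\eps^{-n}.
  \end{equation}
  Set $F(t)=\mathcal F(t,t)$, where
  \begin{equation*}
    \mathcal F(s,t)=\frac1{N^d}\sum_x\int_{\T^d}
    \alpha_s\big(x,u(t,y)\big)\rho(y-x/N)\,dy.
  \end{equation*}
  The increments of $\mathcal F$ in $s$ are bounded by
  \eqref{eq:micro}. After a summation by parts, we replace
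  $N[\rho(y-(x+z)/N)-\rho(y-x/N)]$ by $-z\cdot\nabla\rho(y-x/N)$, at
  the cost $C/(N\eps^2)$ per unit time. The increments in $t$ are
  bounded by \eqref{eq:macro}, whose last term contributes at most
  $C\gamma$ per unit time, by \eqref{eq:BV} and \eqref{eq:rho}. The
  remaining integrands are continuous in $(s,t)$ for $t>0$. We may
  therefore advance $s$ and $t$ alternately along a partition and let
  its mesh tend to zero. With $y=x/N+w$ and $m=\sum_zzp(z)$, we find
  for $\eps\le t\le T$
  \begin{align*}
    F(t)\le F(\eps)+C\eps
    &+\sum_zp(z)\int_\eps^t\!\!\int z\cdot\nabla\rho(w)\,
      \frac1{N^d}\sum_x(\Psi_s-\cJ_{z,s})\big(x,u(s,\tfrac xN+w)\big)
      \,dw\,ds\\
    &+\int_\eps^t\!\!\int\frac{\rho(w)}s\,
      \frac1{N^d}\sum_x\beta_s\big(x,u(s,\tfrac xN+w)\big)\,dw\,ds.
  \end{align*}
  Observe that $k^w(s,x)=\tilde u(s,x/N+w)$ for a function $\tilde u$
  with $\norm{\tilde u(s)-u(s)}_{L^1}\le C/N$. By \eqref{eq:rho} and
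  the Lipschitz continuity in $\kappa$, we can replace $u(s,x/N+w)$ by
  $k^w(s,x)$, with an error at most $C/(N\eps)\le C\eps$. Thus
  \begin{equation}\label{eq:doubled}
    \begin{split}
      F(t)\le F(\eps)+C\eps
      &+\frac C\eps\sup_{w,z}\int_\eps^T
        \big|\av{(\Psi_s-\cJ_{z,s})(\cdot,k^w)}\big|\,ds\\
      &+\sup_w\int_\eps^T\av{\beta_s(\cdot,k^w)}\frac{ds}s,
    \end{split}
  \end{equation}
  where $\abs w\le\eps$ and $z\in\supp p$.

  To estimate the two integrals, fix $w$ and $s$, and abbreviate
  \begin{equation*}
    k=k^w(s,\cdot),\quad \xi=\xi_s^{[w]},\quad
    a=\overline{D^+},\quad b=\overline{D^-},\quad \omega=\bar\xi-k,
  \end{equation*}
  with $D^\pm=(\eta_s-\xi)^\pm$. The configuration $\xi_s^{k(x)}$, whose
  level is constant, differs from $\xi$ at the site $x'$ with
  probability $\abs{k(x')-k(x)}$. By \eqref{eq:heat} and \eqref{eq:k},
  \begin{equation*}
    \frac1{N^d}\sum_{x,x'}q_\sigma(x'-x)\abs{k(x'+z)-k(x)}
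    \le\frac{C\sqrt\sigma}N=CN^{-3/4},\qquad z\in\{0\}\cup\supp p.
  \end{equation*}
  So in every local average centred at $x$ we may exchange
  $\xi_s^{k(x)}$ for $\xi$. Up to errors $O(N^{-3/4})$, which are
  $O(\eps^2)$, this gives
  \begin{equation}\label{eq:exchange}
    \begin{aligned}
      \av{\alpha_s(\cdot,k)}&\simeq\av{\abs{\eta_s-\xi}},\\
      \av{\cJ_{z,s}(\cdot,k)}&\simeq\av{J_z[\xi]},\\
      \av{\beta_s(\cdot,k)}&\simeq\av{a+b-\abs{\bar\eta_s-k}}+\gamma,\\
      \av{\Psi_s(\cdot,k)}&\simeq
        \av{(1-2k)(a+b)-\abs{\bar\eta_s-k}(\bar\eta_s-k)}.
    \end{aligned}
  \end{equation}
  In the same way \eqref{eq:variance} yields
  $\av{\omega^2}\le2\gamma^2+CN^{-3/4}\le C\eps^2$.

  Put $\delta=a-b=\bar\eta_s-\bar\xi$ and $e=a\wedge b$. Then
  $a+b=\abs\delta+2e$ and $\bar\eta_s-k=\delta+\omega$, and hence
  \begin{multline*}
    (1-2k)(a+b)-\abs{\bar\eta_s-k}(\bar\eta_s-k)
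      -(a+b)(1-\bar\eta_s-\bar\xi)\\
    =\big[\abs\delta(\delta+2\omega)
      -\abs{\delta+\omega}(\delta+\omega)\big]+2e(\delta+2\omega).
  \end{multline*}
  The bracket is, up to its sign, a first-order Taylor remainder of
  $r\mapsto r\abs r$, so it is at most $\omega^2$ in absolute value.
  Moreover, $e\abs\delta\le ab$ and $e^2\le ab$. Consequently
  \begin{equation}\label{eq:algebra}
    \big|(1-2k)(a+b)-\abs{\bar\eta_s-k}(\bar\eta_s-k)
      -(a+b)(1-\bar\eta_s-\bar\xi)\big|\le4ab+3\omega^2.
  \end{equation}
  Combining \eqref{eq:exchange} and \eqref{eq:algebra} with
  \eqref{eq:product} and \eqref{eq:current}, we get
  \begin{equation}\label{eq:first}
    \int_\eps^T\big|\av{(\Psi_s-\cJ_{z,s})(\cdot,k^w)}\big|\,ds
    \le C\eps^2.
  \end{equation}
  Next, $a+b-\abs{\bar\eta_s-k}\le2e+\abs\omega$, and so
  $\av{\beta_s(\cdot,k)}\le2\av{ab}^{1/2}+C\eps$. For
  $\eps\le r\le T$ and $r'=\min(2r,T)$, the Cauchy--Schwarz inequality
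  and \eqref{eq:product} give
  \begin{equation*}
    \int_r^{r'}\av{ab}^{1/2}\frac{ds}s
    \le\Big(\frac1r\int_0^{r'}\av{ab}\,ds\Big)^{1/2}\le C\eps.
  \end{equation*}
  At most $C\log N$ such intervals cover $[\eps,T]$. Therefore
  \begin{equation}\label{eq:second}
    \int_\eps^T\av{\beta_s(\cdot,k^w)}\frac{ds}s\le C\eps\log N.
  \end{equation}

  Finally, the replacement of $u$ by $k^w$ and the first line of
  \eqref{eq:exchange} show that
  \begin{equation*}
    F(t)=\int\rho(w)\big\langle|\eta_t-\xi_t^{[w]}|\big\rangle\,dw
    +O(N^{-3/4}).
  \end{equation*}
  By \eqref{eq:rough} we have $F(t)\le C\eps$ for $t\le\eps$. Inserting
  this, \eqref{eq:first}, and \eqref{eq:second} in \eqref{eq:doubled},
  we conclude that $F(t)\le C\eps\log N$ on $[0,T]$. By
  \eqref{eq:levels} and the last bound in \eqref{eq:k}, replacing
  $\xi_t^{[w]}(x)$ by $\xi_t^{u^N(t,x)}(x)$ costs at most $C\eps$. This
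  proves \eqref{eq:main}.
\end{proof}

\begin{remark}
  By \eqref{eq:lattice}, the maps $M_{x,z}$ do not increase the Hamming
  distance. Hence \eqref{eq:main} holds, with an additional term
  $\delta_0$ on the right, for any initial configuration that is
  independent of the clocks and within mean Hamming distance $\delta_0$
  per site of the one in Definition~\ref{def:coupling}.
\end{remark}

\section{Local ordering of the coupled processes}\label{sec:order}

Fix $w$ with $\abs w\le\eps$, and write $k=k^w$ and $\xi=\xi^{[w]}$,
see \eqref{eq:xiw}. The quantities $D^\pm$, $A_z$, and $J_z[\xi]$ refer
to the pair $(\eta_s,\xi_s)$, and as before $a=\overline{D^+}$ and
$b=\overline{D^-}$. We shall prove the following estimates, in which
the constant does not depend on $w$.

\begin{theorem}[{\bf Ordering}]\label{thm:order}
  Suppose that \ref{ass:p}, \ref{ass:u}, and \ref{ass:eta} hold. Then
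  \begin{equation}\label{eq:rough}
    \av{\abs{\eta_t-\xi_t}}\le C(\eps+t),\qquad 0\le t\le T.
  \end{equation}
  For $\eps\le t\le T$ and $z\in\supp p$ we have
  \begin{align}
    \int_0^t\av{ab}\,ds&\le Ct\eps^2,\label{eq:product}\\
    \int_0^t\big|\av{J_z[\xi]}-\av{(a+b)(1-\bar\eta-\bar\xi)}\big|\,ds
    &\le Ct\eps^2.\label{eq:current}
  \end{align}
\end{theorem}

In the next two lemmas, $\zeta$ is any of the four processes
\begin{equation}\label{eq:four}
  \eta,\qquad \xi,\qquad \eta\vee\xi,\qquad \eta\wedge\xi.
\end{equation}
They change only when a clock rings or at one of the times $t_j$. Let
$M_s$ be the map $M_{x,z}$ if the clock $(x,z)$ rings at time $s$, and
the identity if no clock rings. A site where $\zeta_s$ differs from
$M_s\zeta_{s-}$ is called a \emph{defect}. Let $B_\zeta(t)$ be the
expected number of defects during $(0,t]$, divided by $N^d$.

\begin{lemma}\label{lm:defects}
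  For $0\le t\le T+1$,
  \begin{subequations}
    \begin{align}
      \av{\abs{\eta_t-\xi_t}}+2N\sum_zp(z)\int_0^t\av{A_z}\,ds
      &\le C(\eps+t),\label{eq:dissipation}\\
      B_\zeta(t)&\le C(\eps+t).\label{eq:defects}
    \end{align}
  \end{subequations}
\end{lemma}

\begin{proof}
  Clearly $B_\eta=0$. Consider a ring of the clock $(x,z)$ at time $s$.
  Suppose that neither $\theta_{s-}(x)$ nor $\theta_{s-}(x+z)$ lies
  between $k(s,x)$ and $k(s,x+z)$. Then, on these two sites, $\xi$
  agrees with the constant-level process $\xi^{k(s,x)}$ both before and
  after the ring, so $\xi$ has no defect. Otherwise it has at most two.
  The labels are uniform, so by \eqref{eq:k} the rings contribute at
  most
  \begin{equation*}
    4N\sum_zp(z)\int_0^t\av{\abs{\tau_zk-k}}\,ds\le Ct
  \end{equation*}
  to $B_\xi(t)$. Each time $t_j\in(0,t]$ contributes
  $\av{\abs{k(t_j)-k(t_{j-1})}}\le C/N$. Thus $B_\xi(t)\le Ct$.

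  By \eqref{eq:lattice}, the map $M_{x,z}$ lowers the Hamming distance
  between $\eta$ and $\xi$ by exactly $2A_z(x)$, while a defect of
  $\xi$ raises it by at most one. Since
  $\av{\abs{\eta_0-\xi_0}}=\av{|u^N(0)-k(0)|}\le C\eps$, we obtain
  \eqref{eq:dissipation}. Again by \eqref{eq:lattice}, the number of
  defects of $\eta\vee\xi$ or $\eta\wedge\xi$ exceeds that of $\xi$ by
  at most $A_z(x)$ at a ring, and not at all at the times $t_j$. So
  \eqref{eq:defects} follows from \eqref{eq:dissipation}.
\end{proof}

For a random configuration $\zeta$ with law $\mu$, define the entropy
and the Dirichlet form per site by
\begin{gather*}
  S(\zeta)=-\frac1{N^d}\sum_\chi\mu(\chi)\log\mu(\chi),\qquad
  \cE(\zeta)=\frac1{N^d}\sum_x\sum_{i=1}^d\cE_{x,x+e_i},\\
  \cE_{x,y}=\sum_\chi\Big(\sqrt{\mu(\chi^{x,y})}-\sqrt{\mu(\chi)}\Big)^2,
\end{gather*}
where $\chi$ runs through $\{0,1\}^{\T_N^d}$. For $t_j\le s<t_{j+1}$,
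let $\hat\zeta_s$ be the configuration obtained from $\zeta_{t_j}$ by
applying the maps $M_r$, $t_j<r\le s$. On each of these intervals
$\hat\zeta$ is an exclusion process without defects.

\begin{lemma}\label{lm:entropy}
  For $\eps\le t\le T$,
  \begin{equation*}
    \int_0^t\big\langle|\zeta_s-\hat\zeta_s|\big\rangle\,ds\le\frac{Ct}N,
    \qquad
    \int_0^t\cE(\hat\zeta_s)\,ds\le\frac{Ct\log N}N.
  \end{equation*}
\end{lemma}

\begin{proof}
  Choose $n$ with $t_{n-1}<t\le t_n$, and set
  $B_j=B_\zeta(t_{j+1})-B_\zeta(t_j)$. Then $\sum_{j<n}B_j\le Ct$ by
  \eqref{eq:defects}. The maps $M_r$ do not increase the Hamming
  distance, so
  \begin{equation}\label{eq:restart}
    \big\langle|\zeta_s-\hat\zeta_s|\big\rangle\le B_j
    \quad(t_j\le s<t_{j+1}),\qquad
    \big\langle|\zeta_{t_{j+1}}-\hat\zeta_{t_{j+1}-}|\big\rangle\le B_j.
  \end{equation}
  This gives the first claim.

  For the second we need two facts about $S$. One is a form of Fano's
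  inequality: for any two jointly defined random configurations,
  \begin{equation}\label{eq:fano}
    \abs{S(\zeta)-S(\zeta')}\le\av{\abs{\zeta-\zeta'}}\log N+\frac1N.
  \end{equation}
  To see this, note that either of $\zeta$, $\zeta'$ is determined by
  the other together with $\abs{\zeta-\zeta'}$. By subadditivity and
  concavity, $S(\abs{\zeta-\zeta'})$ is at most the entropy of a
  Bernoulli variable with mean $r=\av{\abs{\zeta-\zeta'}}$. The latter
  is at most $r(1-\log r)\le r\log N+1/N$.

  The other fact is the entropy production bound
  \cite[Appendix 1, \S9]{KL}. The uniform measure is invariant, and
  $r\log(r/r')\ge2\sqrt r(\sqrt r-\sqrt{r'})$. Hence, with $\cE_{x,y}$
  evaluated at the law of $\hat\zeta_s$,
  \begin{equation*}
    S(\hat\zeta_{t_{j+1}-})-S(\zeta_{t_j})
    \ge\frac N2\int_{t_j}^{t_{j+1}}
    \frac1{N^d}\sum_{x,z}p(z)\,\cE_{x,x+z}\,ds.
  \end{equation*}
  By \ref{ass:p}, the interchange of $x$ and $x+e_i$ is a product of a
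  bounded number of interchanges of nearby pairs $x'$, $x'+z$ with
  $z\in\supp p$. Each of these acts isometrically on square-summable
  functions of $\chi$. By the triangle inequality, the integrand is
  therefore at least $\cE(\hat\zeta_s)/C$. Summing over $j$, and using
  \eqref{eq:restart} and \eqref{eq:fano}, we find
  \begin{equation}\label{eq:balance}
    \frac NC\int_0^{t_n}\cE(\hat\zeta_s)\,ds
    \le S(\zeta_{t_n})-S(\zeta_0)+\sum_{j<n}B_j\log N+t_n.
  \end{equation}

  It remains to show that $S(\zeta_{t_n})-S(\zeta_0)\le Ct\log N$. We
  have $\abs{\zeta_0-\eta_0}\le\abs{\eta_0-\xi_0}$, so \eqref{eq:fano}
  gives $S(\zeta_0)\ge S(\eta_0)-C\eps\log N$. Let $\zeta'$ have
  independent coordinates with the same means as $\zeta_{t_n}$. Then
  $S(\zeta_{t_n})\le S(\zeta')$ by subadditivity. We can couple
  $\zeta'$ with $\eta_0$ site by site, so that
  \begin{align*}
    \av{\abs{\zeta'-\eta_0}}&=\av{|\E\zeta_{t_n}-u^N(0)|}\\
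    &\le\av{\abs{\eta_{t_n}-\xi_{t_n}}}+\av{|k(t_n)-u^N(0)|}\le Ct.
  \end{align*}
  Here we used $\abs{\zeta-\xi}\le\abs{\eta-\xi}$ and $\E\xi=k$, and
  then \eqref{eq:dissipation}, \eqref{eq:k}, and \eqref{eq:BV}. By
  \eqref{eq:fano}, $S(\zeta_{t_n})\le S(\eta_0)+Ct\log N$. In view of
  \eqref{eq:balance}, the proof is complete.
\end{proof}

\begin{lemma}\label{lm:static}
  Let $\zeta$ be any random configuration, and let $\cE=\cE(\zeta)$.
  For $z\in\supp p$,
  \begin{equation*}
    \big|\av{\zeta\,\tau_z\zeta}-\big\langle\bar\zeta^2\big\rangle\big|
    \le C\big(\cE^{1/2}\log N+\sigma\cE+\sigma^{-1}\big).
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $\phi$ be a function of $\zeta$ that does not depend on
  $\zeta(x)$ and $\zeta(x+e_i)$. Interchanging these two values, we get
  \begin{equation*}
    \E[\phi\,\nabla_i\zeta(x)]=\frac12\sum_\chi\phi(\chi)\,
    \nabla_i\chi(x)\big(\mu(\chi)-\mu(\chi^{x,x+e_i})\big).
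  \end{equation*}
  Factor the last term as a difference of squares. The Cauchy--Schwarz
  inequality then gives
  \begin{equation}\label{eq:ibp}
    \abs{\E[\phi\,\nabla_i\zeta(x)]}
    \le\cE_{x,x+e_i}^{1/2}\big(\E\phi^2\big)^{1/2}.
  \end{equation}
  In particular,
  $\abs{\av{\zeta\,\tau_{y+e_i}\zeta}-\av{\zeta\,\tau_y\zeta}}\le\cE^{1/2}$
  when $y$ and $y+e_i$ are both nonzero. Since $d\ge2$, we can join $z$
  to each $e_i$ by a lattice path of bounded length that avoids the
  origin. It is thus enough to prove the lemma with
  $d^{-1}\sum_i\av{\zeta\,\tau_{e_i}\zeta}$ in place of
  $\av{\zeta\,\tau_z\zeta}$.

  For $0\le s\le2\sigma$ define
  \begin{align*}
    G(s)&=-\frac d{ds}\av{\zeta\,(q_s*\zeta)}
      =\sum_i\av{\nabla_i\zeta\,\nabla_i(q_s*\zeta)}
      =\sum_i\av{|\nabla_i(q_{s/2}*\zeta)|^2},\\
    g(s)&=q_s(0)-q_s(e_1)=-\frac1{2d}\,\frac d{ds}q_s(0).
  \end{align*}
  The function $G$ is nonincreasing, and $G(0)\le d$. Also, $q_s(0)$ is
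  an average of exponentials $e^{-\lambda s}$ with $\lambda\ge0$. So
  $0\le g(s)\le\min(1,Cq_{s/2}(0)/s)$, and by \eqref{eq:heat}
  \begin{equation*}
    g(s)\le C(1+s)^{-2}.
  \end{equation*}
  The function
  $\phi_i(x)=\nabla_i(q_s*\zeta)(x)-g(s)\nabla_i\zeta(x)$ does not
  depend on $\zeta(x)$ and $\zeta(x+e_i)$. Hence \eqref{eq:ibp} yields
  \begin{equation}\label{eq:G}
    \abs{G(s)-g(s)G(0)}=\Big|\sum_i\av{\phi_i\nabla_i\zeta}\Big|
    \le\cE^{1/2}\big(G(2s)^{1/2}+\sqrt d\,g(s)\big).
  \end{equation}
  As $G(2s)\le G(s)$, this first implies $G(2s)\le C(g(s)+\cE)$.
  Inserting that bound in \eqref{eq:G}, we obtain
  \begin{equation*}
    \abs{G(s)-g(s)G(0)}\le C\Big(\frac{\cE^{1/2}}{1+s}+\cE\Big).
  \end{equation*}
  Now integrate over $(0,2\sigma)$, and use
  \begin{gather*}
    \int_0^{2\sigma}G\,ds
      =\av{\zeta^2}-\big\langle\bar\zeta^2\big\rangle,\qquad
    \int_0^{2\sigma}g\,ds=\frac{1-q_{2\sigma}(0)}{2d},\\
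    \frac{G(0)}{2d}=\av{\zeta^2}
      -\frac1d\sum_i\av{\zeta\,\tau_{e_i}\zeta}.
  \end{gather*}
  The terms $\av{\zeta^2}$ cancel, and $q_{2\sigma}(0)\le C/\sigma$.
  The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
  The bound \eqref{eq:rough} is contained in \eqref{eq:dissipation}.

  Let $\zeta$ be one of the processes \eqref{eq:four}, and apply
  Lemma~\ref{lm:static} to $\hat\zeta_s$. Passing from $\hat\zeta_s$ to
  $\zeta_s$ changes the left-hand side by at most
  $4\langle|\zeta_s-\hat\zeta_s|\rangle$. By Lemma~\ref{lm:entropy} and
  the Cauchy--Schwarz inequality in time,
  \begin{equation}\label{eq:replacement}
    \int_0^t\big|\av{\zeta_s\,\tau_z\zeta_s}
      -\big\langle\bar\zeta_s^2\big\rangle\big|\,ds
    \le CtN^{-1/2}(\log N)^{3/2}=Ct\eps^2.
  \end{equation}

  Write $\zeta^+=\eta\vee\xi$ and $\zeta^-=\eta\wedge\xi$. Then
  $\eta=\zeta^-+D^+$, $\xi=\zeta^-+D^-$, and
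  $\zeta^+=\zeta^-+D^++D^-$. Expanding the products, we find the two
  identities
  \begin{align*}
    \zeta^+\tau_z\zeta^++\zeta^-\tau_z\zeta^-
      -\eta\,\tau_z\eta-\xi\,\tau_z\xi&=A_z,\\
    \big(\overline{\zeta^+}\big)^2+\big(\overline{\zeta^-}\big)^2
      -\bar\eta^2-\bar\xi^2&=2ab.
  \end{align*}
  Subtract them and use \eqref{eq:replacement} four times. Together
  with the dissipation bound \eqref{eq:dissipation}, this gives
  \begin{equation*}
    2\int_0^t\av{ab}\,ds\le\int_0^t\av{A_z}\,ds+Ct\eps^2
    \le\frac{Ct}N+Ct\eps^2,
  \end{equation*}
  which is \eqref{eq:product}.

  Finally,
  $\av{j_z\zeta}=\langle\bar\zeta\rangle-\av{\zeta\,\tau_z\zeta}$, and
  \begin{equation*}
    \overline{\zeta^+}\big(1-\overline{\zeta^+}\big)
    -\overline{\zeta^-}\big(1-\overline{\zeta^-}\big)
    =(a+b)(1-\bar\eta-\bar\xi).
  \end{equation*}
  Hence \eqref{eq:current} follows from \eqref{eq:replacement} for
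  $\zeta^+$ and $\zeta^-$.
\end{proof}

\section{Convergence of local observables}\label{sec:local}

We now remove the coupling from the statement. Let
$\delta_N=N^{-1/4}(\log N)^{7/4}$, let $1\le\ell<N/2$, and let
$\Lambda$ be a nonempty subset of $\{-\ell,\dots,\ell\}^d$. Denote by
$\mu_{t,x}^\Lambda$ the law of $(\eta_t(x+y))_{y\in\Lambda}$, and by
$\nu_\kappa^\Lambda$ the Bernoulli product measure on
$\{0,1\}^\Lambda$. Set
\begin{equation*}
  \eta_t^\Lambda(x)=\frac1{\abs\Lambda}\sum_{y\in\Lambda}\eta_t(x+y).
\end{equation*}
Theorem~\ref{thm:main}, \eqref{eq:levels}, and \eqref{eq:BV} imply that
for every $y\in\Lambda$
\begin{equation}\label{eq:window}
  \frac1{N^d}\sum_x\E\abs{\eta_t(x+y)-\xi_t^{u^N(t,x)}(x+y)}
  \le C\Big(\delta_N+\frac\ell N\Big).
\end{equation}
For each $x$, the configuration $\xi_t^{u^N(t,x)}$ has exactly the law
$\nu_{u^N(t,x)}$. This leads to the following theorem.

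\begin{theorem}\label{thm:local}
  Suppose that \ref{ass:p}, \ref{ass:u}, and \ref{ass:eta} hold. For
  $0\le t\le T$,
  \begin{align}
    \frac1{N^d}\sum_x
      \big\|\mu_{t,x}^\Lambda-\nu_{u^N(t,x)}^\Lambda\big\|_{TV}
      &\le C\abs\Lambda\Big(\delta_N+\frac\ell N\Big),\label{eq:TV}\\
    \av{|\eta_t^\Lambda-u^N(t)|}
      &\le C\Big(\delta_N+\frac\ell N+\abs\Lambda^{-1/2}\Big),
      \label{eq:blocks}\\
    \E\sup_\varphi\Big|\frac1{N^d}\sum_x\varphi\Big(\frac xN\Big)\eta_t(x)
      -\int_{\T^d}\varphi\,u(t)\,dy\Big|&\le C\delta_N,
      \label{eq:empirical}
  \end{align}
  where the supremum is over all $\varphi$ with
  $\norm\varphi_{W^{1,\infty}(\T^d)}\le1$.
\end{theorem}

\begin{proof}
  The total variation distance is at most the probability that two
  coupled samples differ, so \eqref{eq:TV} follows by summing
  \eqref{eq:window} over $y\in\Lambda$. Averaging \eqref{eq:window}
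  over $y$ instead, and using that the mean of $\abs\Lambda$
  independent Bernoulli variables has variance at most
  $1/\abs\Lambda$, we get \eqref{eq:blocks}. For \eqref{eq:empirical},
  let $\Lambda$ be the whole cube with $\ell=\lceil N^{1/2}\rceil$.
  Replacing $\eta_t$ by $\eta_t^\Lambda$ changes the sum by at most
  $C\ell/N$, uniformly in $\varphi$, and the integral differs from
  $N^{-d}\sum_x\varphi(x/N)u^N(t,x)$ by at most $C/N$. Now apply
  \eqref{eq:blocks}.
\end{proof}

\subsection{An example}

The following case gives a lower bound. Let $p(e_1)=1$, let
$p(\pm e_i)=1$ for $i\ge2$, and let $p$ vanish otherwise. Take $N$ even
and
\begin{equation*}
  u_0(y)=
  \begin{cases}
    1,&0\le y_2<1/2,\\
    0,&1/2\le y_2<1.
  \end{cases}
\end{equation*}
Here $m=e_1$, and $u_0$ does not depend on $y_1$, so $u(t)=u_0$ for all
$t$. The law of $\eta_t$ is invariant under translations in the
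directions $e_i$, $i\ne2$, and the mean currents in these directions
have zero divergence. The jumps in the direction $e_2$ are symmetric,
and therefore
\begin{equation*}
  \pt\E\eta_t=N(\tau_{e_2}+\tau_{-e_2}-2)\,\E\eta_t.
\end{equation*}
Let $X$ be the random walk on $\Z$ that starts at zero and jumps to
each neighbour at rate one. Then
$\E\eta_t(x)=\E\,u^N(0,x+X_{Nt}e_2)$. For fixed $t>0$ and large $N$,
the central limit theorem gives
\begin{equation*}
  \frac1{N^d}\sum_x\abs{\E\eta_t(x)-u^N(t,x)}
  =\frac2N\,\E\operatorname{dist}(X_{Nt},N\Z)
  \ge\frac1C\sqrt{\frac tN}.
\end{equation*}
Thus \eqref{eq:main} cannot hold with an exponent larger than $1/2$.

\begin{thebibliography}{99}

\bibitem{AFP}
L.~Ambrosio, N.~Fusco, and D.~Pallara.
\newblock {\em Functions of Bounded Variation and Free Discontinuity
  Problems}.
\newblock Oxford University Press, 2000.

\bibitem{AV}
E.~D. Andjel and M.~E. Vares.
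\newblock Hydrodynamic equations for attractive particle systems on $\Z$.
\newblock {\em J. Stat. Phys.}, 47:265--288, 1987.

\bibitem{Car}
J.~Carrillo.
\newblock Entropy solutions for nonlinear degenerate problems.
\newblock {\em Arch. Ration. Mech. Anal.}, 147:269--361, 1999.

\bibitem{CCL}
B.~Cockburn, F.~Coquel, and P.~LeFloch.
\newblock An error estimate for finite volume methods for
  multidimensional conservation laws.
\newblock {\em Math. Comp.}, 63:77--103, 1994.

\bibitem{CHR}
G.~M. Coclite, H.~Holden, and N.~H. Risebro.
\newblock Singular diffusion with Neumann boundary conditions.
\newblock arXiv:2004.12428, 2020.

\bibitem{GJ}
P.~Gon\c calves and M.~Jara.
\newblock Nonlinear fluctuations of weakly asymmetric interacting
  particle systems.
\newblock {\em Arch. Ration. Mech. Anal.}, 212:597--644, 2014.

\bibitem{GOVW}
N.~Grunewald, F.~Otto, C.~Villani, and M.~G. Westdickenberg.
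\newblock A two-scale approach to logarithmic Sobolev inequalities and
  the hydrodynamic limit.
\newblock {\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 45:302--351,
  2009.

\bibitem{GPV}
M.~Z. Guo, G.~C. Papanicolaou, and S.~R.~S. Varadhan.
\newblock Nonlinear diffusion limit for a system with nearest neighbor
  interactions.
\newblock {\em Comm. Math. Phys.}, 118:31--59, 1988.

\bibitem{JM}
M.~Jara and O.~Menezes.
\newblock Non-equilibrium fluctuations of interacting particle systems.
\newblock arXiv:1810.09526, 2018.

\bibitem{Joh}
K.~Johansson.
\newblock Shape fluctuations and random matrices.
\newblock {\em Comm. Math. Phys.}, 209:437--476, 2000.

\bibitem{KL}
C.~Kipnis and C.~Landim.
\newblock {\em Scaling Limits of Interacting Particle Systems}.
\newblock Springer, Berlin, 1999.

\bibitem{Kru}
S.~N. Kru\v zkov.
\newblock First order quasilinear equations in several independent
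  variables.
\newblock {\em Mat. Sb. (N.S.)}, 81(123):228--255, 1970.

\bibitem{Kuz}
N.~N. Kuznetsov.
\newblock Accuracy of some approximate methods for computing the weak
  solutions of a first-order quasi-linear equation.
\newblock {\em USSR Comput. Math. Math. Phys.}, 16(6):105--119, 1976.

\bibitem{Lan}
C.~Landim.
\newblock Conservation of local equilibrium for attractive particle
  systems on $\Z^d$.
\newblock {\em Ann. Probab.}, 21:1782--1808, 1993.

\bibitem{LOY}
C.~Landim, S.~Olla, and H.-T. Yau.
\newblock First-order correction for the hydrodynamic limit of
  asymmetric simple exclusion processes in dimension $d\ge3$.
\newblock {\em Comm. Pure Appl. Math.}, 50:149--203, 1997.

\bibitem{Lig}
T.~M. Liggett.
\newblock Coupling the simple exclusion process.
\newblock {\em Ann. Probab.}, 4:339--356, 1976.

\bibitem{MM}
A.~Menegaki and C.~Mouhot.
\newblock A consistence-stability approach to hydrodynamic limit of
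  interacting particle systems on lattices.
\newblock {\em S\'eminaire Laurent Schwartz, EDP et applications},
  2021--2022.

\bibitem{Ole}
O.~A. Ole\u\i nik.
\newblock Discontinuous solutions of non-linear differential equations.
\newblock {\em Uspekhi Mat. Nauk}, 12(3):3--73, 1957.

\bibitem{Rez}
F.~Rezakhanlou.
\newblock Hydrodynamic limit for attractive particle systems on $\Z^d$.
\newblock {\em Comm. Math. Phys.}, 140:417--448, 1991.

\bibitem{Ros}
H.~Rost.
\newblock Non-equilibrium behaviour of a many particle process: density
  profile and local equilibria.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 58:41--53, 1981.

\bibitem{Sep}
T.~Sepp\"al\"ainen.
\newblock Existence of hydrodynamics for the totally asymmetric simple
  $K$-exclusion process.
\newblock {\em Ann. Probab.}, 27:361--415, 1999.

\bibitem{Yau}
H.-T. Yau.
\newblock Relative entropy and hydrodynamics of Ginzburg--Landau models.
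\newblock {\em Lett. Math. Phys.}, 22:63--80, 1991.

\end{thebibliography}
\end{document}
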